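# The Axiom of Choice Conjecture is false

Claude

*Autonomous unpublished manuscript*

**Abstract.** Woodin's Axiom of Choice Conjecture says that ZF proves the following: if $\delta$ is extendible, then collapsing $V_\delta$ forces the Axiom of Choice. We refute it, assuming only that ZFC is consistent with an extendible cardinal. Every countable transitive model of ZFC extends to a model of ZF + DC in which all its extendible cardinals remain extendible and no set forcing restores choice. In an appendix we prove in ZFC that small forcing creates no exacting or ultraexacting cardinals, answering two questions of Lücke and Poveda.

## 1. Introduction

Woodin [W1, W2] made two conjectures saying that an extendible cardinal imposes global structure on the universe. The HOD Conjecture says that, in ZFC, it makes $V$ close to HOD. The Axiom of Choice Conjecture says that, in ZF, it makes $V$ close to a model of choice. Both conflict with large cardinals beyond choice [BKW]. This conflict drives the recent work on exacting cardinals [ABL, LP], where many results depend on which side is right. We settle the second conjecture.

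In ZF, a cardinal $\delta$ is *extendible* if for every $\gamma>\delta$ there is an elementary $j:V_\gamma\to V_{\gamma'}$ with critical point $\delta$ and $j(\delta)>\gamma$.

**The Axiom of Choice Conjecture** (Woodin [W1, W2]). *ZF proves that if $\delta$ is extendible, then $\mathrm{Col}(\omega,V_\delta)$ forces the Axiom of Choice.*

Blass [Bl] showed that some set forcing restores choice exactly when the principle SVC holds: there is a set $S$ such that every nonempty set is a surjective image of $S\times\gamma$ for some ordinal $\gamma$. SVC implies one of the Kinna–Wagner principles $\mathrm{KWP}_\alpha$, which say that every set injects into $\mathcal P^\alpha(\gamma)$ for some ordinal $\gamma$. Here $\mathcal P^\alpha$ is the iterated power set, with unions at limits.

### Previous results

Assuming the HOD Conjecture, Woodin [W1, Theorem 229] proved in ZF that if $\delta$ is extendible, then every set of ordinals is ${<}\delta$-generic over one inner model of ZFC.

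Duncan, Goldberg and Karagila [DGK] recently proved a dichotomy in ZF from a supercompact cardinal. Either every sufficiently large regular cardinal is $\omega$-Jónsson, or $L(\mathcal P^\alpha(\mathrm{Ord}))\models\mathrm{SVC}$ for every $\alpha$. They call the failure of the first alternative the Axiom of Choice Hypothesis (ACH). They also derive SVC itself from a supercompact cardinal and a fragment of choice for well-ordered families. They ask whether an extendible cardinal and ACH imply SVC, and whether a nontrivial failure of choice with supercompactness is consistent relative to large cardinals in ZFC [DGK, §5].

In the other direction, Monro [Mo], Karagila [K2] and Shani [Sh] violated successively weaker Kinna–Wagner principles. All of them fail in the Bristol model [K1], which is built over $L$. Hayut and Shani [HS] built such models over arbitrary ground models. These constructions are not known to preserve extendibility. To our knowledge, the conjecture could previously be refuted only from hypotheses not known to be consistent relative to the traditional large cardinals.

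### The theorem

**Theorem A.** *Let $N$ be a countable transitive model of ZFC. There is a transitive model $M\supseteq N$ of ZF + DC, with the same ordinals, such that:*

1. *Every extendible cardinal of $N$ is extendible in $M$. If $\theta$ is a limit ordinal and $N$ has a nontrivial elementary embedding $V_\theta\to V_\theta$, then so does $M$.*
2. *In $M$, for every $\alpha$ there is a nonempty set that is not a surjective image of $\mathcal P^\alpha(\gamma)$ for any ordinal $\gamma$. Hence SVC and every $\mathrm{KWP}_\alpha$ fail, and no set forcing over $M$ restores choice.*
3. *Every sufficiently large regular cardinal of $N$ is regular in $M$, and its stationary subsets in $N$ remain stationary. Hence ACH holds in $M$.*

Each axiom of ZF in $M$ needs only finitely many axioms in $N$. So the usual reflection argument gives the following.

**Corollary B.** *If ZFC + "there is an extendible cardinal" is consistent, then so is ZF + DC + ACH + "there is an extendible cardinal" + ¬SVC. In particular, the Axiom of Choice Conjecture is then false.*

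This answers both questions from [DGK]. It also shows that the second alternative of their dichotomy cannot be strengthened to SVC. Adding a proper class of extendible cardinals or of rank-into-rank embeddings to the hypothesis does not repair the conjecture, provided that hypothesis is consistent with ZFC. Woodin asked whether the HOD Conjecture implies the Axiom of Choice Conjecture (see [DGK]); by Corollary B, it can do so only vacuously. We do not decide the HOD Conjecture.

### The idea

We build layers $A_\xi$ of indiscernible points, one for each ordinal $\xi$. As in Monro's construction, each point is coded by a generic set of earlier objects.

The difficulty is that an embedding $j\in N$ must lift to a map that *belongs to* the new model. We therefore use supports that are not well-orderable. At level $\xi$, a support is a family of points indexed by a set from the model built so far. The images under $j$ of all small supports form a directed system, and at each level their direct limit is again a single support. It plays the role of Silver's master condition.

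The supports and their inclusions form a category. Section 2 turns such a category into a model with atoms. That section is a version of the known connection between atomic toposes and permutation models [F, BS], using Fraïssé sequences [Ku]. Sections 3–5 contain the construction, and Section 6 removes the atoms.

Fix $N$. Ordinals, cardinals and inaccessibility are those of $N$, and $N_\theta=V_\theta^N$. ZFA is ZF with atoms.

## 2. Models from categories

An *amalgamation category* is a category $\mathcal C$, either a set or a definable class of $N$, such that:

- it has an initial object $0$;
- every arrow is monic;
- any two arrows with the same domain can be completed to a commutative square.

A *realization* of $\mathcal C$ consists of disjoint nonempty sets $P(c)$, one for each object $c$, and maps $q\mapsto q\cdot u$ from $P(d)$ to $P(c)$, one for each arrow $u:c\to d$. These satisfy $q\cdot\mathrm{id}=q$ and $(q\cdot v)\cdot u=q\cdot(vu)$. We call $p\in P(c)$ a *parameter* of *type* $\mathrm{tp}(p)=c$. Write $p\le q$ if $p=q\cdot u$ for some $u$. We require:

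- **(R1)** The preorder $\le$ is directed.
- **(R2)** If $q\cdot u=q\cdot v$, then $u=v$.
- **(R3)** Every map $q\mapsto q\cdot u$ is onto.

The realization need not belong to $N$.

**Lemma 2.1.** *Every amalgamation category has a realization.*

*Proof.* The category is countable. By amalgamation and bookkeeping, build a chain $c_0\to c_1\to\cdots$ such that for every $u:c_n\to d$ there are $m\ge n$ and $v:d\to c_m$ with $vu$ equal to the chain map. Let $P(c)=\varinjlim_n\mathrm{Hom}(c,c_n)$, with arrows acting by composition.

The identities of the $c_n$ witness (R1), and monicity gives (R2). For (R3), amalgamate a representative $c\to c_n$ with the given arrow $c\to d$, and map the amalgam back into the chain. ∎

For the rest of this section, $\mathcal C$ is the union of a definable increasing sequence of full subcategories $\mathcal C_\xi\in N$ containing $0$, and $P$ restricts to a realization $P_\xi$ of each $\mathcal C_\xi$. A constant sequence is allowed. We treat parameters as atoms.

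*Names* are defined by recursion in $N$. Each name $\sigma$ has a type $c_\sigma$, and a value $\sigma[p]$ for each $p\in P(c_\sigma)$.

- For each $c$ there is an atom name $\dot p_c$ of type $c$, with $\dot p_c[p]=p$.
- A set name of type $c$ is a pair $(c,T)$. Here $T\in N$ is a set of triples $(u,v,\sigma)$, where $\sigma$ is a name and $u:c\to d$ and $v:c_\sigma\to d$ have a common codomain. Its value is
$$(c,T)[p]=\{\sigma[q\cdot v]:(u,v,\sigma)\in T,\ q\cdot u=p\}.$$

Let $W(\mathcal C)$ be the collection of all values. It is transitive, and it is the union of the $W(\mathcal C_\xi)$. Its language has $\in$ and predicates for "$p\in P(c)$" and "$p=q\cdot u$".

A *term over $d$* is a pair $\mathbf t=(\sigma,v)$ with $v:c_\sigma\to d$. Put $\mathbf t[q]=\sigma[q\cdot v]$. For $a:d\to e$, put $a\mathbf t=(\sigma,av)$.

There are the obvious names for pairs, and check names of type $0$ for elements of $N$. If $\Sigma\in N$ is a set of names, let $\mathrm{val}(\Sigma)$ be the set of all their values. It has a name of type $0$, whose triples are $(0\to c_\sigma,\mathrm{id},\sigma)$ for $\sigma\in\Sigma$.

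**Lemma 2.2.**

(a) *For each formula $\varphi$ there is a relation $d\Vdash\varphi(\vec{\mathbf t})$, definable in $N$ and independent of the realization, such that for every $q\in P(d)$,*
$$W(\mathcal C)\models\varphi(\vec{\mathbf t}[q])\iff d\Vdash\varphi(\vec{\mathbf t}).$$

(b) *Let $c\in\mathcal C_\xi$ and $p\in P(c)$, and let $\Sigma\in N$ be a set of $\mathcal C_\xi$-names. Suppose $X\subseteq\mathrm{val}(\Sigma)$ is definable in $W(\mathcal C)$ from values at $p$ of terms over $c$. Then $X=(c,T)[p]$ for a set $T$ of triples $(u,v,\sigma)$ with $u,v\in\mathcal C_\xi$ and $\sigma\in\Sigma$.*

(c) *$W(\mathcal C)$ satisfies the axioms of ZFA, including Collection, except that Power Set may fail and the atoms may form a proper class. If $\mathcal C\in N$, it satisfies all of ZFA. Its pure sets are exactly the elements of $N$.*

*Proof.* (a) For atomic formulas, work in one $\mathcal C_\xi$ containing the terms. Let $\mathbf t=((c,T),w)$ be a term over $d$. Call $(a,\mathbf s)$ a *member* of $\mathbf t$ if $a$ has domain $d$ and $\mathbf s=(\sigma,a'v)$, where $(u,v,\sigma)\in T$ and $a'u=aw$. By (R1) and (R2),
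$$\mathbf t[q]=\{\mathbf s[r]:(a,\mathbf s)\text{ is a member of }\mathbf t,\ r\cdot a=q\}.$$
Define, by recursion on the ranks of names:

- $d\Vdash\mathbf s\in\mathbf t$ iff $\mathrm{cod}(a)\Vdash a\mathbf s=\mathbf s'$ for some member $(a,\mathbf s')$ of $\mathbf t$;
- $d\Vdash\mathbf s\subseteq\mathbf t$ iff $\mathrm{cod}(a)\Vdash\mathbf s'\in a\mathbf t$ for every member $(a,\mathbf s')$ of $\mathbf s$.

Equality of set terms is double inclusion. An atom term has no members and equals only itself. The required equivalence follows by induction, using (R3). The restrictions of the two predicates to $P_\xi$ have names of type $0$, so they reduce to membership.

Negation and conjunction are treated classically. Finally, $d\Vdash\exists x\,\varphi(x,\vec{\mathbf t})$ iff $\mathrm{cod}(a)\Vdash\varphi(\mathbf s,a\vec{\mathbf t})$ for some $a$ and $\mathbf s$. This clause is correct by (R1) and (R3).

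(b) Suppose $X$ is defined by $\varphi(x,\vec{\mathbf t}[p])$. Let $T$ consist of the triples of the stated form with $\mathrm{cod}(u)\Vdash\varphi((\sigma,v),u\vec{\mathbf t})$. Apply (a) and the directedness of $P_\xi$.

(c) Finitely many elements are always values of terms at a single parameter. So (b) gives Separation, Pairing and Union. Extensionality for sets, Foundation and Infinity are clear.

For Collection over $(c,T)[p]$, choose in $N$, for each triple in $T$, a name witnessing the existential clause in (a). By (R3), the values of the chosen names include all the required witnesses. If $\mathcal C\in N$, then by (b) all subsets of a given set have names in one set of names. This gives Power Set.

By $\in$-induction, a pure set $\tau[p]$ is contained in some $N_\rho$. It then equals $\{y\in N_\rho:\mathrm{tp}(p)\Vdash\check y\in\tau\}$, which is in $N$. ∎

A set is *supported by $p$* if it is definable from $p$ and elements of $N$. Evaluation of names is definable by recursion. So by (b), a set is supported by $p$ exactly when it is the value at $p$ of a name of type $\mathrm{tp}(p)$. Part (b) also gives:

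> **(2.3)** Let $p\in P_\xi$, and let $X$ be a subset of a set in $W(\mathcal C_\xi)$. If $p$ supports $X$ in $W(\mathcal C)$, then $X\in W(\mathcal C_\xi)$ and $p$ supports $X$ there.

A *code* of type $c$ is an equivalence class of set names of type $c$ under $c\Vdash\sigma=\tau$, cut down to its members of least rank. For any one $p\in P(c)$, evaluation at $p$ is a bijection from the codes of type $c$ onto the sets supported by $p$.

We often specify a code by defining its value from $p$. By Lemma 2.2, the code is computed in $N$ and depends neither on $p$ nor on the realization. So a transfinite recursion whose steps are definitions of this kind produces a sequence of codes in $N$.

## 3. The categories $\mathcal C_\xi$

We define amalgamation categories $\mathcal C_\xi\in N$ by recursion. The category $\mathcal C_0$ has one object and one arrow. The recursion maintains the following features.

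- Objects and arrows of $\mathcal C_\xi$ are sequences of length $\xi$, and an arrow also records its domain and codomain. Restriction to $\eta<\xi$ is a functor into $\mathcal C_\eta$.
- For an object $c$, the coordinate $c(\eta)$ is a $\mathcal C_\eta$-code of type $c|\eta$ for a pair $(x,R)$. Let $\mathrm{supp}(c)$ be the set of $\eta$ for which $x\neq\emptyset$.
- For an arrow $u:c\to d$, the coordinate $u(\eta)$ is a $\mathcal C_\eta$-code of type $d|\eta$ for an injection between the corresponding sets $x$.
- Padding with empty sets and empty maps identifies $\mathcal C_\eta$ with a full subcategory of $\mathcal C_\xi$. We omit empty coordinates, so that this is a literal inclusion.
- The padded identity is an arrow $c|\eta\to c$. Every arrow from an object of $\mathcal C_\eta$ to $c$ factors through it.

So a realization $P_\xi$ of $\mathcal C_\xi$ restricts to a realization $P_\eta$ of $\mathcal C_\eta$. Write $p|\eta$ for the image of $p$ under the arrow $c|\eta\to c$. Then $(q\cdot u)|\eta=(q|\eta)\cdot(u|\eta)$. Let $W_\xi=W(\mathcal C_\xi)$.

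### Points

Let $\eta<\xi$, and let $p\in P_\xi$ have type $c$. Put
$$(x_\eta(p),R_\eta(p))=c(\eta)[p|\eta].$$
If $p=q\cdot u$, put $f^\eta_{pq}=u(\eta)[q|\eta]$. This is an injection $x_\eta(p)\to x_\eta(q)$, and these injections commute.

Let $A_\eta$ be the direct limit of this system over $P_{\eta+1}$. Its elements are the *points of level $\eta$*. Let $\iota^\eta_p:x_\eta(p)\to A_\eta$ be the limit map of $p|(\eta+1)$, and let $A_\eta(p)$ be its range.

For $p\in P_\xi$, define
$$D_\xi(p)=\{b\in P_\xi:\ \exists\zeta<\xi\ \ \forall\eta\in[\zeta,\xi)\ \ A_\eta(b)\subseteq A_\eta(p)\}.$$
Thus $D_0(p)=\emptyset$, and $p\in D_\xi(p)$ for $\xi>0$. If $b\le p$ or $b\in D_\xi(p)$, then $D_\xi(b)\subseteq D_\xi(p)$.

### The successor step

Let $H_\xi$ be the closure of $P_\xi$ under forming finite sets. A *datum over $p\in P_\xi$* is a pair $(x,R)\in W_\xi$, supported by $p$, such that
$$x\text{ is a set of pairwise disjoint nonempty subsets of }H_\xi,\qquad R\subseteq x\times D_\xi(p).$$
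Let $p\le q$, and let $(x,R)$ and $(y,S)$ be data over $p$ and $q$. An *embedding* between them is an injection $f:x\to y$, supported by $q$, such that
$$z\,R\,b\iff f(z)\,S\,b\qquad\text{for all }z\in x\text{ and }b\in D_\xi(p).$$

The objects of $\mathcal C_{\xi+1}$ are the sequences $c^\frown k$, where $c\in\mathcal C_\xi$ and $k$ is a code of type $c$ for a datum. The arrows $c^\frown k\to d^\frown l$ are the sequences $u^\frown f$, where $u:c\to d$ and $f$ is a code of type $d$ such that $f[q]$ embeds $k[q\cdot u]$ into $l[q]$.

Arrows compose by composing embeddings. This makes sense because $D_\xi$ is monotone.

### The limit step

For limit $\xi$, the objects of $\mathcal C_\xi$ are the sequences $c\in N$ with $c|\eta\in\mathcal C_\eta$ for all $\eta<\xi$ that satisfy the following Easton condition.

> **(E)** If $\xi$ is inaccessible, then the inaccessible cardinals in $\mathrm{supp}(c)$ are bounded below $\xi$.

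The arrows between them are the sequences in $N$ all of whose proper restrictions are arrows.

At both kinds of step, the object with empty support is initial. All arrows are monic, because embeddings are injective. The next lemma supplies amalgamation and so completes the recursion.

**Lemma 3.1 (Disjoint amalgamation).** *Let $u_i:c\to d_i$ $(i=1,2)$ be arrows of $\mathcal C_\xi$. There are $v_i:d_i\to e$ with $v_1u_1=v_2u_2$ such that, at every level, the ranges of the injections given by $v_1$ and $v_2$ meet exactly in the range of the one given by $v_1u_1$. Thus, for $s\in P(e)$ and $\eta<\xi$,*
$$A_\eta(s\cdot v_1)\cap A_\eta(s\cdot v_2)=A_\eta(s\cdot v_1u_1).$$

*Proof.* We construct $e,v_1,v_2$ coordinate by coordinate. At level $\eta<\xi$, work in a realization of $\mathcal C_\eta$, which exists by induction. Take $s\in P(e|\eta)$. Let $q_i=s\cdot(v_i|\eta)$ and $p=q_i\cdot(u_i|\eta)$. Disjointness below $\eta$ gives
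$$D_\eta(q_1)\cap D_\eta(q_2)=D_\eta(p).$$

The given $\eta$th coordinates provide a datum $(x,R)$ over $p$, data $(y_i,S_i)$ over $q_i$, and embeddings $f_i:x\to y_i$. Let $y$ be the disjoint union of $y_1$ and $y_2\setminus f_2[x]$, with elements represented as $\{i\}\times z$. Let $g_i:y_i\to y$ be the natural injections with $g_1f_1=g_2f_2$. Put
$$S=\{(g_i(z),b):z\,S_i\,b,\ i=1,2\}.$$

To see that $g_1$ is an embedding, suppose that $b\in D_\eta(q_1)$, $g_1(z)=g_2(z')$ and $z'\,S_2\,b$. Then $z=f_1(z_0)$ and $z'=f_2(z_0)$ for some $z_0\in x$. Also $b\in D_\eta(q_2)$, so $b\in D_\eta(p)$. Hence $z_0\,R\,b$, and so $z\,S_1\,b$. The argument for $g_2$ is symmetric.

Let $e(\eta)$ code $(y,S)$, and let $v_i(\eta)$ code $g_i$. Since $\mathrm{supp}(e)=\mathrm{supp}(d_1)\cup\mathrm{supp}(d_2)$, condition (E) holds at limits. ∎

**Corollary 3.2.** *If $\xi>0$ and $c\in\mathcal C_\xi$, there is $u:c\to d$ in $\mathcal C_\xi$ such that $b\notin D_\xi(b\cdot u)$ for all $b\in P(d)$.*

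*Proof.* Let $Z$ consist of the non-inaccessible ordinals below $\xi$, together with $\xi-1$ if $\xi$ is a successor. Then $Z$ is cofinal in $\xi$. Consider the object with support $Z$ whose data there have one element and the empty relation. Amalgamate it disjointly with $c$ over $0$. ∎

**Lemma 3.3 (Recognizing parameters).**

(a) *Let $s\in P_{\xi+1}$ and $p\le s|\xi$. Let $f$ embed a datum over $p$, with code $k$, into $(x_\xi(s),R_\xi(s))$. Then there is $p^+\le s$ of type $\mathrm{tp}(p)^\frown k$ with $p^+|\xi=p$ and $\iota^\xi_{p^+}=\iota^\xi_s\circ f$.*

(b) *A parameter $p\in P_{\xi+1}$ is determined by $\mathrm{tp}(p)$, $p|\xi$ and $\iota^\xi_p$. For limit $\xi$, a parameter in $P_\xi$ is determined by its proper restrictions.*

*Proof.* For (a), write $p=(s|\xi)\cdot u$. Extend $u$ by the code of $f$, and apply the resulting arrow to $s$.

For (b), write two candidates as $s\cdot u$ and $s\cdot u'$. By (R2), $u$ and $u'$ agree below $\xi$. In the successor case they also agree at $\xi$, since $\iota^\xi_s$ is injective. ∎

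**Lemma 3.4 (Direct limits).** *Work in $W_\eta$. Let $I\subseteq H_\eta$ be a directed preorder. Suppose we are given data $(x_i,R_i)$ over $p_i$ for $i\in I$, with commuting embeddings $f_{ii'}$ for $i\le i'$. Suppose $r\in P_\eta$ supports this whole system, and $D_\eta(p_i)\subseteq D_\eta(r)$ for all $i$.*

*Then from the system one can define a datum $(y,S)$ over $r$ and injections $g_i:x_i\to y$ such that $g_i=g_{i'}f_{ii'}$, $y=\bigcup_i g_i[x_i]$, and*
$$z\,R_i\,b\iff g_i(z)\,S\,b\qquad\text{for all }z\in x_i\text{ and }b\in D_\eta(p_i).$$

*Proof.* Form the direct limit of the sets $x_i$. Represent an equivalence class $K$ of pairs $(i,z)$ by the set $\bigcup_{(i,z)\in K}\{i\}\times z\subseteq H_\eta$. These sets are nonempty and pairwise disjoint. Let $y$ be their collection, let $g_i$ be the limit maps, and put
$$S=\{(g_i(z),b):i\in I,\ z\,R_i\,b\}\subseteq y\times D_\eta(r).$$

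Suppose $g_i(z)=g_{i'}(z')$, $z'\,R_{i'}\,b$ and $b\in D_\eta(p_i)$. Choose $m\ge i,i'$. Then $f_{im}(z)=f_{i'm}(z')$, and this element is $R_m$-related to $b$. Hence $z\,R_i\,b$. ∎

**Corollary 3.5.** *For every chain $c_0\to c_1\to\cdots$ in $\mathcal C_\xi$ that belongs to $N$, there is in $N$ a sequence of arrows $w_n:c_n\to e$ commuting with the chain.*

*Proof.* Build $e$ and the $w_n$ coordinate by coordinate. At level $\eta$, apply Lemma 3.4 with $I=\omega$, $r\in P(e|\eta)$ and $p_n=r\cdot(w_n|\eta)$. Condition (E) holds because $\mathrm{supp}(e)=\bigcup_n\mathrm{supp}(c_n)$. ∎

## 4. The model with atoms

Let $\mathcal C=\bigcup_\xi\mathcal C_\xi$, and fix a realization $P$ of it. From now on, $P_\xi$ is the restriction of $P$. Put $W_\infty=W(\mathcal C)=\bigcup_\xi W_\xi$.

We first show that a parameter can be enlarged below level $\xi$ with no new decisions above level $\xi$. Call an arrow of $\mathcal C_{\xi+1}$ *lean* if its $\xi$th coordinate codes a bijection.

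**Lemma 4.1.** *Fix $c\in\mathcal C$ and an ordinal $\xi$.*

(a) *For all $p\in P(c)$ and $b\in P_\xi$, there are a lean $u:c|(\xi+1)\to d$ and $q\in P(d)$ with $q\cdot u=p|(\xi+1)$ and $b\le q$.*

(b) *From $c$ and a lean $u:c|(\xi+1)\to d$, one can define in $N$ arrows $u^*:c\to e$ and $w:d\to e$ with the following property. Whenever $p\in P(c)$, $q\in P(d)$ and $q\cdot u=p|(\xi+1)$, there is $s\in P(e)$ with*
$$s\cdot u^*=p,\qquad s\cdot w=q,\qquad A_\xi(s)=A_\xi(p).$$

*Proof.* (a) Take $t\in P_{\xi+1}$ above $p|(\xi+1)$ and $b$. Let $f:x_\xi(p)\to x_\xi(t)$ be the associated embedding. The restriction of the datum of $t$ to $\mathrm{ran}(f)$ is a datum over $t|\xi$.

By Lemma 3.3(a), there is $q\le t$ with this datum and with $q|\xi=t|\xi\ge b$. Now apply Lemma 3.3 to $q$ and $f$. It shows that $p|(\xi+1)\le q$ by a lean arrow.

(b) Put $e|(\xi+1)=d$ and $u^*|(\xi+1)=u$. All later coordinates of $u^*$ will code identity maps.

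At level $\eta>\xi$, take $s\in P(e|\eta)$ and let $p'=s\cdot(u^*|\eta)$. Then $s$ and $p'$ have the same points at every level in $[\xi,\eta)$. Hence
$$D_\eta(s)=D_\eta(p').\tag{1}$$
Let $e(\eta)$ code the datum $c(\eta)[p']$, regarded as a datum over $s$. Let $u^*(\eta)$ code the identity. The supports of $e$ and $c$ agree above $\xi$, so (E) holds. Let $w$ be the canonical arrow $e|(\xi+1)\to e$.

Given $p$ and $q$, take $t\ge p,q$. Write $p=t\cdot a$ and $q=(t|(\xi+1))\cdot a_0$. Let $a^*$ be the sequence that agrees with $a_0$ through level $\xi$ and with $a$ above $\xi$.

We claim that for every $\eta\ge\xi+1$, the sequence $a^*|\eta$ is an arrow $e|\eta\to\mathrm{tp}(t)|\eta$, and $(a^*|\eta)(u^*|\eta)=a|\eta$. The first case is (R2), and limit cases are immediate. At a successor step, $a(\eta)$ is an embedding of the datum of $c$. The datum of $e$ is the same, and by (1) so is the set $D_\eta$ on which the relation must be preserved. So $a(\eta)$ is also an embedding of the datum of $e$.

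Now $s=t\cdot a^*$ is as required. ∎

**Lemma 4.2 (Subsets appear early).** *If $Y\in W_\xi$ and $X\in W_\infty$ is a subset of $Y$, then $X\in W_{\xi+1}$. Hence $W_\infty$ satisfies Power Set, and $\mathcal P(Y)\in W_{\xi+1}$.*

*Proof.* Write $X=\tau[p]$ with $p\in P(c)$. Choose a set $\Sigma\in N$ of $\mathcal C_\xi$-names with $Y\subseteq\mathrm{val}(\Sigma)$. Consider the triples $(u,v,\sigma)$ in which $u:c|(\xi+1)\to d$ is lean, $\sigma\in\Sigma$ and $v:c_\sigma\to d$. Let $T$ consist of those for which
$$e\Vdash(\sigma,wv)\in(\tau,u^*),$$
where $e,u^*,w$ come from Lemma 4.1(b).

By that lemma, whenever $q\cdot u=p|(\xi+1)$, we have $\sigma[q\cdot v]\in X$ iff $(u,v,\sigma)\in T$. By Lemma 4.1(a), every element of $Y$ has this form $\sigma[q\cdot v]$. So $X$ is the value of the $\mathcal C_{\xi+1}$-name $(c|(\xi+1),T)$ at $p|(\xi+1)$. ∎

**Lemma 4.3 (Every level is new).** *In $W_\infty$, no set $Y\in W_\xi$ maps onto $A_\xi$.*

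*Proof.* We first show that a point $\alpha\in A_\xi$ supported by $s$ lies in $A_\xi(s)$. Choose $t$ and $u$ with $t\cdot u=s$ and $\alpha\in A_\xi(t)$. By Lemma 2.2(a), $\alpha\in A_\xi(t')$ for every $t'$ with $t'\cdot u=s$. Amalgamate $u$ disjointly with itself and use (R3). This gives two such parameters $t_1,t_2$ with $A_\xi(t_1)\cap A_\xi(t_2)=A_\xi(s)$. So $\alpha\in A_\xi(s)$.

Now let $F:Y\to A_\xi$ be supported by $p$. Each $y\in Y$ has the form $\sigma[b]$ with $b\in P_\xi$. Lemma 4.1 gives $s\ge p,b$ with $A_\xi(s)=A_\xi(p)$. This $s$ supports $F(y)$, so $F(y)\in A_\xi(p)$. But $A_\xi(p)\ne A_\xi$, by Corollary 3.2 applied at $\xi+1$ and (R3). ∎

**Lemma 4.4 (Points are coded by sets).** *For $\xi>0$ and $\alpha\in A_\xi$, let*
$$E_\xi(\alpha)=\{b\in P_\xi:\ \alpha=\iota^\xi_q(z)\text{ and }z\,R_\xi(q)\,b\text{ for some }q\in P_{\xi+1}\text{ and some }z\}.$$
*Then $E_\xi$ is injective.*

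*Proof.* By directedness and the definition of an embedding,
$$b\in E_\xi(\iota^\xi_q(z))\iff z\,R_\xi(q)\,b\qquad\text{whenever }b\in D_\xi(q|\xi).\tag{2}$$

Let $\alpha\ne\alpha'$. Write $\alpha=\iota^\xi_q(z)$ and $\alpha'=\iota^\xi_q(z')$ with $q\in P_{\xi+1}$. The sets $z,z'$ belong to $W_\xi$. After enlarging $q$ and replacing $z,z'$ by their images, we may therefore assume that $p=q|\xi$ supports both. Let $(x,R)$ be the level-$\xi$ datum of $q$.

Take $u:\mathrm{tp}(p)\to d$ from Corollary 3.2. For $b\in P(d)$ with $b\cdot u=p$, the pair
$$(x,\ R\cup\{(z,b)\})$$
is a datum over $b$, defined uniformly from $b$. Let $k$ be its code. Since $b\notin D_\xi(p)$, the identity embeds $(x,R)$ into this datum. So we have an arrow $\mathrm{tp}(q)\to d^\frown k$.

By (R3), choose $q^*$ that this arrow sends to $q$, and let $b=q^*|\xi$. Then $b\in D_\xi(b)$. By (2), $b\in E_\xi(\alpha)\setminus E_\xi(\alpha')$. ∎

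Let $\mathbb A=P_1$. In $W_\infty$, define $V_0(\mathbb A)=\mathbb A$ and $V_{\alpha+1}(\mathbb A)=\mathbb A\cup\mathcal P(V_\alpha(\mathbb A))$, with unions at limits. Put
$$W=\bigcup_\alpha V_\alpha(\mathbb A).$$
This is a model of ZFA whose atoms form the *set* $\mathbb A$. Every subset in $W_\infty$ of a set in $W$ belongs to $W$.

**Lemma 4.5.** *In $W_\infty$, every set is in bijection with a set in $W$.*

*Proof.* An injection $i:P_\xi\to W$ induces an injection $i^*$ into $W$ of all objects built from atoms in $P_\xi$. Namely, put $i^*(p)=(0,i(p))$ for atoms and $i^*(X)=(1,i^*[X])$ for sets. So it suffices to define injections $i_\xi:P_\xi\to W$ by recursion in $W_\infty$.

Let $i_1$ be the identity. At limits, put $i_\xi(p)=\langle i_\eta(p|\eta):0<\eta<\xi\rangle$. At successors, put
$$i_{\xi+1}(p)=i_\xi^*\Big(\big\langle\mathrm{tp}(p),\ p|\xi,\ \{(z,E_\xi(\iota^\xi_p(z))):z\in x_\xi(p)\}\big\rangle\Big).$$
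The argument of $i^*_\xi$ involves only atoms from $P_\xi$. These maps are injective by Lemmas 3.3(b) and 4.4. ∎

**Lemma 4.6.** *$W$ satisfies DC.*

*Proof.* Let $\lhd$ be a relation on a set in which every element has a $\lhd$-successor. Let $p\in P(c_0)$ support $\lhd$, and let $\mathbf t_0[p]$ be a given element of the set.

Using Lemma 2.2(a) and choice in $N$, choose arrows $a_n:c_n\to c_{n+1}$ and terms $\mathbf t_{n+1}$ with $c_{n+1}\Vdash a_n\mathbf t_n\lhd\mathbf t_{n+1}$. Here the term for $\lhd$ is carried along the chain. Take $w_n:c_n\to e$ from Corollary 3.5, and take $q$ with $q\cdot w_0=p$. Then $\langle\mathbf t_n[q\cdot w_n]:n<\omega\rangle$ is a $\lhd$-chain supported by $q$. ∎

We will need canonical names for the levels of $W$. Let $\Sigma_0=\{\dot p_c:c\in\mathcal C_1\}$, and take unions at limits. Let $\Sigma_{\alpha+1}$ consist of $\Sigma_0$ and all $\mathcal C_{\alpha+2}$-names $(c,T)$ whose triples use only names from $\Sigma_\alpha$. Thus $\Sigma_\alpha$ is a set of $\mathcal C_{\alpha+1}$-names. By induction, Lemmas 4.2 and 2.2(b) give
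$$V_\alpha(\mathbb A)=\mathrm{val}(\Sigma_\alpha).\tag{3}$$

**Lemma 4.7 (Locality).** *If $\theta$ is a beth fixed point, then $\mathcal C_\xi,\Sigma_\xi\in N_\theta$ for all $\xi<\theta$. Moreover, $N_\theta$ correctly computes these objects, and the relation $\Vdash$ for bounded $\in$-formulas about their names, by definitions that do not depend on $\theta$.*

*Proof.* Bounded formulas are absolute between $W_\xi$ and $W_\infty$. For them, $\Vdash$ is computed by the rank recursion in Lemma 2.2, with bounded quantifiers ranging over members of terms. This uses only $\mathcal C_\xi$ and the names that occur hereditarily in the terms.

Data and embeddings at level $\xi$ have rank below $\omega+\omega$ over $P_\xi$. By Lemma 2.2(b), their codes are therefore obtained from $\mathcal C_\xi$ by countably many applications of the power set.

Being a datum or an embedding is a bounded statement, given names for $H_\xi$ and $D_\xi$. Whether $s\cdot v\in D_\xi(s\cdot u)$ is decided by comparing the ranges coded by $v(\eta)$ and $u(\eta)$ for $\eta<\xi$. These comparisons are again bounded statements.

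By induction, everything needed to construct $\mathcal C_\xi$ and $\Sigma_\xi$ has rank below $(|\xi|+\aleph_0)^+$. Since $N_\theta$ is closed under subsets in $N$, it carries out these recursions correctly. ∎

## 5. Lifting elementary embeddings

**Theorem 5.1.** *Let $\theta,\theta'$ be beth fixed points. Let $j:N_\theta\to N_{\theta'}$ be an elementary embedding in $N$ with critical point $\kappa$. Assume that $j(\kappa)>\theta$ or that $\theta'=\theta$.*

*Then $W$ contains a $\Delta_0$-elementary map $\hat\jmath:V_\theta(\mathbb A)\to W$ that extends $j$, is the identity on $V_\kappa(\mathbb A)$, and satisfies $\hat\jmath(V_\alpha(\mathbb A))=V_{j(\alpha)}(\mathbb A)$ for all $\alpha<\theta$.*

*Proof.* Let $\lambda=\sup j[\theta]$. We claim that $\lambda$ is singular and that
$$\text{for every }\eta\in(\kappa,\lambda)\text{ there is }\xi<\min(\eta,\theta)\text{ with }j(\xi)>\eta.\tag{4}$$
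Suppose $j(\kappa)>\theta$. Then $\mathrm{cf}(\lambda)\le\theta<\lambda$. For $\eta<j(\kappa)$, take $\xi=\kappa$. For larger $\eta$, take any $\xi<\theta$ with $j(\xi)>\eta$.

Suppose instead that $\theta'=\theta$. By Kunen's theorem, $\lambda=\theta$ is the supremum of the critical sequence $\langle\kappa_n\rangle$. Take $\xi=\kappa_n$ if $\kappa_n<\eta<\kappa_{n+1}$, and $\xi=\kappa_n+1$ if $\eta=\kappa_{n+1}$. This proves the claim.

Write $\mathcal C_{<\theta}=\bigcup_{\xi<\theta}\mathcal C_\xi$, and similarly $P_{<\theta}$. By Lemma 4.7, $j$ is a functor $\mathcal C_{<\theta}\to\mathcal C_\lambda$. It satisfies $j(c|\xi)=j(c)|j(\xi)$ and $j(c)|\kappa=c|\kappa$, and likewise for arrows.

By (E), the inaccessibles in $\mathrm{supp}(c)\cap\kappa$ form a bounded subset of $\kappa$, which $j$ fixes. Since $\kappa$ is inaccessible,
$$\kappa\notin\mathrm{supp}(j(c))\qquad\text{for all }c\in\mathcal C_{<\theta}.\tag{5}$$

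**Lifting $j$ to parameters.** For $\kappa\le\eta\le\lambda$ and $r\in P_\eta$, an *$\eta$-lift over $r$* is a function $J:P_{<\theta}\to P_\eta$, supported by $r$, such that:

- **(L1)** $\mathrm{tp}(J(p))=j(\mathrm{tp}(p))|\eta$, and $J(q\cdot u)=J(q)\cdot(j(u)|\eta)$.
- **(L2)** $J(p)|\kappa=p|\kappa$.
- **(L3)** $A_\zeta(J(p))\subseteq A_\zeta(r)$ whenever $\kappa\le\zeta<\eta$.
- **(L4)** $J(p)\le s$ whenever $s\in P_\eta$ lies above both $r$ and $p|\eta$.

By recursion in $N$, we define objects $e_\eta\in\mathcal C_\eta$ and codes $\dot J_\eta$ of type $e_\eta$ such that $\dot J_\eta[r]$ is an $\eta$-lift over $r$ for each $r\in P(e_\eta)$. They will cohere: for $\kappa\le\zeta<\eta$,
$$e_\eta|\zeta=e_\zeta,\qquad \dot J_\eta[r](p)|\zeta=\dot J_\zeta[r|\zeta](p).$$
We also maintain that $\mathrm{supp}(e_\eta)$ is contained in $Z=\bigcup\{\mathrm{supp}(j(c)):c\in\mathcal C_{<\theta}\}$.

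*Stages $\kappa$ and $\kappa+1$.* Use the object $0$ and the map $p\mapsto p|\kappa$. This is a $\kappa$-lift. By (5), it is also a $(\kappa+1)$-lift.

*From $\eta>\kappa$ to $\eta+1$.* Let $r\in P(e_\eta)$ and $J=\dot J_\eta[r]$. Take the least $\xi$ as in (4). The image under $j$ of the arrow $c|\xi\to c$ restricts to an identity arrow in $\mathcal C_{\eta+1}$. So $j(c)|(\eta+1)=j(c|\xi)|(\eta+1)$, and (L1) gives $J(p)=J(p|\xi)$.

By (2.3), the restriction of $J$ to $P_\xi$ belongs to $W_\eta$ and is supported there by $r$. In $W_\eta$, form the following system indexed by $I=P_\xi\subseteq H_\eta$.

- To $p$ of type $c$, assign the datum $(x_p,R_p)=j(c)(\eta)[J(p)]$ over $J(p)$.
- To $p=q\cdot u$, assign the embedding $f_{pq}=j(u)(\eta)[J(q)]$.

The system commutes by (L1), and $r$ supports it. Since $\eta>\kappa$, condition (L3) gives $J(p)\in D_\eta(r)$. Hence
$$D_\eta(J(p))\subseteq D_\eta(r).\tag{6}$$
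Lemma 3.4 now provides a datum $(y,S)$ over $r$ and injections $g_p:x_p\to y$. Extend $e_\eta$ by the code of $(y,S)$ to obtain $e_{\eta+1}$. The set $y$ is empty unless $\eta\in Z$.

Let $r^+\in P(e_{\eta+1})$, and use the notation above with $r=r^+|\eta$. Given $p\in P_{<\theta}$ of type $c$, take any $s\in P_{\eta+1}$ above $r^+$ and $p|(\eta+1)$. By (L4), $J(p)\le s|\eta$.

The map $f^\eta_{r^+s}\circ g_{p|\xi}$ is supported by $s|\eta$, because $r$ and $p|\xi$ lie below $s|\eta$. By (6), it embeds $(x_{p|\xi},R_{p|\xi})$ into the level-$\eta$ datum of $s$. So Lemma 3.3(a) gives $J^+(p)\le s$ with
$$\mathrm{tp}(J^+(p))=j(c)|(\eta+1),\qquad J^+(p)|\eta=J(p),\qquad \iota^\eta_{J^+(p)}=\iota^\eta_{r^+}\circ g_{p|\xi}.\tag{7}$$

By Lemma 3.3(b), these conditions determine $J^+(p)$ independently of $s$. So $r^+$ supports $J^+$, and (L2)–(L4) hold. If $p=q\cdot u$, then $J^+(q)\cdot(j(u)|(\eta+1))$ also satisfies (7), because $g_{q|\xi}\circ f_{p|\xi,\,q|\xi}=g_{p|\xi}$. This proves (L1). Let $\dot J_{\eta+1}$ code $J^+$.

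*Limit $\eta>\kappa$.* Let $e_\eta$ be the union of the earlier $e_\zeta$. We check (E). If $\eta$ is inaccessible, then $\eta<\lambda$, so we may take $\xi$ as in (4). Then
$$Z\cap\eta=\bigcup\{\mathrm{supp}(j(c))\cap\eta:c\in\mathcal C_\xi\}.$$
Each $j(c)|\eta$ satisfies (E), and $|\mathcal C_\xi|<\eta$. So the inaccessibles in $Z\cap\eta$ are bounded below $\eta$. Thus $e_\eta\in\mathcal C_\eta$.

Let $r\in P(e_\eta)$ and $J_\zeta=\dot J_\zeta[r|\zeta]$. The sequence of the $J_\zeta$ is supported by $r$. Given $p$ of type $c$, take any $s\in P_\eta$ above $r$ and $p|\eta$. By (L4) and (R2), for each $\zeta\in[\kappa,\eta)$ there is a unique arrow $w_\zeta$ with
$$J_\zeta(p)=(s|\zeta)\cdot w_\zeta.$$
These arrows cohere by uniqueness. Their sequence is a pure set of $W_\infty$, so it belongs to $N$. It therefore defines an arrow $w:j(c)|\eta\to\mathrm{tp}(s)$ of $\mathcal C_\eta$.

Put $J_\eta(p)=s\cdot w$. By Lemma 3.3(b), this is the unique element of $P_\eta$ whose restrictions are the $J_\zeta(p)$. So it does not depend on $s$, and $J_\eta$ is an $\eta$-lift over $r$. This completes the recursion.

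Fix $r\in P(e_\lambda)$, and let $J=\dot J_\lambda[r]\in W_\infty$. Then
$$\mathrm{tp}(J(p))=j(\mathrm{tp}(p)),\qquad J(q\cdot u)=J(q)\cdot j(u),$$
and $J$ is the identity on $P_{<\kappa}$.

**Lifting $j$ to sets.** For $\sigma\in\Sigma_\theta$ and $p\in P(c_\sigma)$, put
$$\hat\jmath(\sigma[p])=j(\sigma)[J(p)].$$
Given finitely many values $\sigma_i[p_i]$, choose $q\in P_{<\theta}$, of type $d$, with $p_i=q\cdot v_i$. Let $\mathbf t_i=(\sigma_i,v_i)$. Then $j(\mathbf t_i)[J(q)]=j(\sigma_i)[J(p_i)]$. For bounded $\varphi$, Lemmas 2.2(a) and 4.7 give
$$\varphi(\vec{\mathbf t}[q])\iff d\Vdash\varphi(\vec{\mathbf t})\iff j(d)\Vdash\varphi(j(\vec{\mathbf t}))\iff\varphi(j(\vec{\mathbf t})[J(q)]).$$
So $\hat\jmath$ is well defined and $\Delta_0$-elementary.

The map $\hat\jmath$ is definable in $W_\infty$ from $J$ and $j$. By (3), it is a subset of $V_\theta(\mathbb A)\times V_\lambda(\mathbb A)$. Hence it belongs to $W$.

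Check names show that $\hat\jmath$ extends $j$. The canonical names for $\mathrm{val}(\Sigma_\alpha)$ show that it sends $V_\alpha(\mathbb A)$ to $V_{j(\alpha)}(\mathbb A)$. It is the identity on $V_\kappa(\mathbb A)$, because $j$ fixes $\Sigma_\kappa$ pointwise and $J$ fixes $P_{<\kappa}$ pointwise. ∎

## 6. Proof of Theorem A

In $W$, let $Q$ be the set of functions from countable ordinals into $\mathbb A$, ordered by extension. Its conditions are subsets of $\omega_1\times\mathbb A\in W_1$. So $Q\in W_2$ by Lemma 4.2.

Let $g\subseteq Q$ be $W$-generic, and let $M$ be the class of pure sets of $W[g]$.

The model $W[g]$ satisfies ZFA. It also satisfies DC: use DC in $W$ to choose descending conditions together with names for successive elements of a chain, and then take the union of the conditions. So $M$ is a transitive model of ZF + DC that contains $N$ and has the same ordinals.

The generic well-orders $\mathbb A$. Using the map $i^*$ from Lemma 4.5, it follows that every set in $W[g]$ is in bijection with a set in $M$.

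**Proof of (1).** In $W$, let $B_0=\emptyset$ and $B_{\gamma+1}=\mathcal P(Q\times B_\gamma)$, with unions at limits. These are sets of $Q$-names, and $V_\gamma^M=\{\tau^g:\tau\in B_\gamma\}$.

Let $j$ and $\hat\jmath$ be as in Theorem 5.1, and let $\gamma<\theta$. The map $\hat\jmath$ fixes $Q$ and all its conditions. It is fully elementary from $V_\alpha(\mathbb A)$ to $V_{j(\alpha)}(\mathbb A)$ for each $\alpha<\theta$. Hence $\hat\jmath(B_\gamma)=B_{j(\gamma)}$.

For each formula $\varphi$, the forcing relation for "$V_\gamma^M\models\varphi$" is given by a recursion bounded by $Q$ and $B_\gamma$. So $\hat\jmath$ sends it to the corresponding relation for $j(\gamma)$. Therefore
$$k(\tau^g)=\hat\jmath(\tau)^g$$
defines an elementary embedding $V_\gamma^M\to V_{j(\gamma)}^M$ that agrees with $j$ on ordinals. It is a pure set of $W[g]$, so it belongs to $M$.

If $\kappa$ is extendible in $N$ and $\gamma>\kappa$, choose a beth fixed point $\theta>\gamma$ and an embedding $j$ with critical point $\kappa$ and $j(\kappa)>\theta$. The resulting maps $k$ show that $\kappa$ is extendible in $M$.

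If $j:N_\theta\to N_\theta$, the maps for $\gamma<\theta$ combine to a map $k:V_\theta^M\to V_\theta^M$ in $M$. It fixes $V^M_{\kappa_0}$ pointwise, so $V^M_{\kappa_0}\prec V^M_{\kappa_1}$. Applying $k$ repeatedly shows that the $V^M_{\kappa_n}$ form an elementary chain with union $V_\theta^M$. So $k$ is elementary.

**Proof of (2).** Fix $\alpha$, and let $\xi=2+\alpha$. By Lemma 4.5, $A_\xi$ is in bijection in $W_\infty$ with some $A'\in W$. In $W[g]$, the set $A'$ is in bijection with some $X\in M$. Suppose that $\mathcal P^\alpha(\gamma)$ maps onto $X$ in $M$.

In $W$, let $Y_0$ be the set of check $Q$-names for ordinals below $\gamma$. Let $Y_{\beta+1}=\mathcal P(Q\times Y_\beta)$, with unions at limits. The values of the names in $Y_\alpha$ are the elements of $\mathcal P^\alpha(\gamma)^M$. By Lemma 4.2 and induction, $W_{2+\beta}$ computes this hierarchy through stage $\beta$. So $Q\times Y_\alpha\in W_\xi$.

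Let $\dot F\in W$ name a surjection from $\mathcal P^\alpha(\gamma)^M$ onto $A'$. Send $(t,\tau)\in Q\times Y_\alpha$ to the element of $A'$ that $t$ forces to be $\dot F(\tau)$, or to a fixed element of $A'$ if there is none. This is a surjection in $W$ from $Q\times Y_\alpha$ onto $A'$. It contradicts Lemma 4.3.

The failure of $\mathrm{KWP}_\alpha$ follows at once. If $S\subseteq V_\alpha^M$, then $S\times\gamma\subseteq\mathcal P^{\alpha+2}(\gamma)$ for every $\gamma$. So SVC fails. By Blass's theorem, no set forcing restores choice.

**Proof of (3).** Fix a set $\Sigma\in N$ of $\mathcal C_2$-names with $Q\subseteq\mathrm{val}(\Sigma)$. Let $\mu=|\Sigma|+|\mathcal C_3|$, counting arrows. Let $\gamma>\mu$ be regular in $N$. We show that every unbounded $X\subseteq\gamma$ in $M$ has an unbounded subset in $N$.

Let $\dot X\in W$ be a $Q$-name for $X$. For $t\in Q$, the set $X_t=\{\beta<\gamma:t\text{ forces }\beta\in\dot X\}$ is pure, so it belongs to $N$. By Lemma 4.2, the function $t\mapsto X_t$ is supported by some $p\in P_3$.

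Every $t\in Q$ has the form $\sigma[q\cdot v]$ with $\sigma\in\Sigma$, $q\in P_3$ and $q\cdot u=p$. By Lemma 2.2(a), $N$ computes $X_t$ from $(u,v,\sigma)$. So the family $\{X_t:t\in Q\}$ has size at most $\mu$ in $N$, and its bounded members have a common bound below $\gamma$. Since $X=\bigcup_{t\in g}X_t$, some $X_t\subseteq X$ is unbounded.

It follows that $\gamma$ is regular in $M$, and that every club of $\gamma$ in $M$ contains a club from $N$. So stationary sets are preserved.

In particular, the ordinals of cofinality $\omega$ below $\gamma$ split in $M$ into $\gamma$ stationary sets. A regular cardinal with such a partition is not $\omega$-Jónsson [DGK, §3.1]. So ACH holds. ∎

## Appendix. Small forcing creates no exacting cardinals

This appendix is independent of the rest of the paper and takes place in ZFC.

A cardinal $\lambda$ is *exacting* [ABL] if for all $\alpha<\lambda<\zeta$ there are $X\prec V_\zeta$ with $V_\lambda\cup\{\lambda\}\subseteq X$ and an elementary $j:X\to V_\zeta$ with $j(\lambda)=\lambda$ and $\alpha\le\mathrm{crit}(j)<\lambda$. It is *ultraexacting* if one can also require $j|V_\lambda\in X$.

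Lücke and Poveda proved the next theorem assuming the Weak HOD Conjecture [LP, Theorem 1.7]. They asked whether it can fail without that assumption [LP, Questions 3 and 5]. It cannot.

**Theorem C.** *Let $G$ be generic for a poset $\mathbb P\in H(\lambda)$. Then $\lambda$ is exacting in $V[G]$ if and only if it is exacting in $V$. The same holds for ultraexacting cardinals.*

*Proof.* It is shown in [LP, §2.3] that such forcing preserves both properties. By [LP, Theorem 1.6], both properties pass from $V[G]$ to $V$ if $\mathrm{cf}^V(\lambda)=\omega$. So assume that $\lambda$ is exacting in $V[G]$. It suffices to show that $\mu=\mathrm{cf}^V(\lambda)$ equals $\omega$.

Exacting cardinals have cofinality $\omega$, so $\mu\le|\mathbb P|+\aleph_0<\lambda$. Let $S$ be the set of increasing continuous cofinal functions $\mu\to\lambda$ that belong to $V$. By the Laver–Woodin theorem [La], $V$ is definable in $V[G]$ from a parameter $z$ of rank below $\lambda$. So $S$ is definable in $V[G]$ from $z$, $\mu$ and $\lambda$.

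Choose a sufficiently correct $V[G]_\zeta$. Choose an embedding $j:X\to V[G]_\zeta$ as in the definition, with critical point above $\mu$ and the rank of $z$. Then $S\in X$ and $j(S)=S$. Take $f\in S\cap X$. Then $j(f)\in S$, and $j(f)(i)=j(f(i))$ for all $i<\mu$.

If $\mu>\omega$, then in $V$ the functions $f$ and $j(f)$ agree on a club of $\mu$. So $j$ fixes some $\gamma$ with $\mathrm{crit}(j)<\gamma<\lambda$. Its restriction to $V[G]_{\gamma+2}$ contradicts Kunen's theorem. ∎
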